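\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\qp}{\mathbf{Q}_p}
\newcommand{\zp}{\mathbf{Z}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\tor}{\mathfrak{t}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lat}{\mathfrak{l}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\aug}{\mathfrak{a}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
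\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Multiplicities of Iwasawa modules and analytic Jacquet modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize
For every quasi-split $p$-adic reductive group, we show that the locally analytic vectors of an admissible Banach representation with an infinitesimal character have a finite-dimensional Jacquet module, and we give a sharp bound in terms of the reduction modulo $p$. For the patched representations of $\GL_2(F)$ attached to irreducible Galois representations, the characters of this module are, up to a twist, the points of the patched eigenvariety.
\end{abstract}

\section{Introduction}

This article extends to all quasi-split $p$-adic groups the finiteness theorem for analytic Jacquet modules that Colmez \cite{Co} and Dospinescu \cite{Do} proved for $\GL_2(\qp)$. We also obtain a form of their non-vanishing criterion for $\GL_2(F)$, with $F$ any finite extension of $\qp$. As $(\varphi,\Gamma)$-modules are not available in this generality, we count multiplicities instead.

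\subsection{Notation}

Let $G$ be the group of $\qp$-points of a connected quasi-split reductive group over $\qp$, for instance $\GL_n(F)$. Let $B=TN$ be a Borel subgroup and $\bar N$ the unipotent radical of the opposite one. Dimensions of groups and analyticity are taken over $\qp$. We put
$$d=\dim G,\qquad \nu=\dim N,\qquad \beta=\dim B=d-\nu .$$
The coefficient field $L$ is a finite extension of $\qp$ splitting $G$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $k$. We write $\g,\bb,\tor,\nn$ for the Lie algebras tensored with $L$, $W$ for the Weyl group of $(\g,\tor)$, and $Z(\g)$ for the centre of $U(\g)$. Let $\omega$ be the algebraic character $t\mapsto\det(\Ad(t)|\nn)$ of $T$.

We fix in \ref{dim} a small compact open subgroup $H$, and put $\Lambda(H)=\OO[[H]][1/p]$. If $\Pi$ is an admissible Banach representation of $G$, its continuous dual $\Pi^*$ is a finitely generated $\Lambda(H)$-module. The reduction modulo $\varpi$ of a lattice in $\Pi^*$ has a Hilbert--Samuel polynomial, whose degree is the Gelfand--Kirillov dimension $\dim\Pi$. When $\dim\Pi=\nu$, let $\mu(\Pi)$ be its leading coefficient divided by the one obtained from $\mathcal C(G/B,L)$. We call $\Pi$ \emph{pure} if $\Pi^*$ has no nonzero submodule of smaller dimension. Topologically irreducible representations are pure.

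\subsection{The case of $\GL_2(\qp)$ and later work}

For a locally analytic representation $\pi$ of $G$, let $J(\pi)$ be the largest Hausdorff quotient of $\pi$ on which $N$ acts trivially. Its dual is $J^*(\pi)=(\pi^*)^N$. This module controls the maps from $\pi$ \emph{to} principal series. It differs from Emerton's module $J_B(\pi)$, which is built from invariants under a compact open subgroup of $N$ \cite{Em}.

Let $\Pi(V)$ be the representation of $\GL_2(\qp)$ attached to an absolutely irreducible two-dimensional Galois representation $V$. By \cite[Th.~1.1]{Do} and \cite[Th.~0.1]{Co}, the space $J^*(\Pi(V)^{\an})$ has dimension at most $2$, and it is nonzero exactly when $V$ is trianguline.

Beyond $\GL_2(\qp)$, the natural hypothesis is that $\Pi^{\an}$ has an infinitesimal character. It holds for many representations of global origin \cite{DPS1}, and implies $\dim\Pi<2\nu$ when $\nu>0$ \cite{DPS2}. For $\GL_2(F)$ and $p>2$, Sorgdrager \cite{So} proved that it implies $\dim\Pi\le\nu$, and P.~Ding \cite{DiP} then proved that $\Pi^{\an}$ has finite length. The latter is the closest result to ours, and offers another route to the finiteness of $J(\Pi^{\an})$ for that group. Both proofs rest on explicit computations in rank one. We know of no general finiteness theorem for $J(\Pi^{\an})$ in higher rank.

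\subsection{The analytic Jacquet module}

Our first result requires neither unitarity, nor irreducibility, nor any condition on $p$ or on $\dim\Pi$.

\begin{theorem}\label{A}
Let $\Pi$ be an admissible Banach representation of $G$ such that $\Pi^{\an}$ is killed by an ideal of finite codimension of $Z(\g)$. Then $J^*(\Pi^{\an})$ is finite-dimensional, and it is the whole kernel of $\nn$ on $(\Pi^{\an})^*$.
\end{theorem}

The next statement makes this quantitative.

\begin{theorem}\label{B}
Let $\Pi$ be as in Theorem \ref{A}, and pure.

1) If $J^*(\Pi^{\an})\neq0$, then $\dim\Pi=\dim G/P$ for a parabolic subgroup $P$ defined over $\qp$.

2) If $\dim\Pi=\nu$, then $\dim_LJ^*(\Pi^{\an})\le |W|\cdot\mu(\Pi)$. For every $G$, equality holds for $\Pi=\mathcal C(G/B,L)$.
\end{theorem}

We prove more. With no hypothesis on $Z(\g)$, the same conclusions hold for the $\tor$-finite vectors in the kernel of $\nn$ (Theorem \ref{general}). Hence, for \emph{every} admissible Banach representation $\Pi$, the space
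$$\bigoplus_{\eta:T\to L^*}\Hom_G\big(\Pi^{\an},(\Ind_B^G\eta)^{\an}\big)$$
is finite-dimensional. For $\Pi(V)$, our method gives the bound $2$ when the Sen weights of $V$ do not differ by a nonzero integer. In the remaining case it gives only $4$ (Remark \ref{gl2}).

The proof compares two growth rates. At the $n$-th radius of analyticity, a pure representation of dimension $j$ gives a module over a completed enveloping algebra, of multiplicity $O(p^{nj})$. A simple highest weight module of dimension $j$ has at least $p^{nj}$ non-isomorphic conjugates at that radius, and these occur together. So only boundedly many such modules can occur.

The passage between $\Pi^*$ modulo $p$ and a fixed radius goes back to \cite{ST1,AW}, and is used to control subquotients in rank one in \cite{DiP,Xi}. The simplicity of completed highest weight modules and the study of their conjugates come from F\'eaux de Lacroix \cite{Fe} and Orlik--Strauch \cite{OS}. We prove the versions we need, for all $p$.

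\subsection{Trianguline representations}

Let $G=\GL_n(F)$ with $p\nmid 2n$, and let $M_\infty$ be a patched module over the ring $R_\infty$ of \cite[\S2]{CEG}. An $L$-point $x$ of $R_\infty[1/p]$ gives an $n$-dimensional representation $\rho_x$ of $\mathrm{Gal}(\bar F/F)$. It also gives an admissible unitary Banach representation $\Pi_x$, whose dual is the fibre of $M_\infty[1/p]$ at $x$. Let $X_\infty$ be the patched eigenvariety \cite{BHS}, \cite[\S4.1.2]{DiY}.

\begin{theorem}\label{C}
Suppose that $\rho_x$ is absolutely irreducible. Then $J(\Pi_x^{\an})$ is finite-dimensional. Suppose moreover that $n=2$, or more generally that $\dim\Pi_x\le\nu$. Then a character $\eta:T\to L^*$ occurs in $J(\Pi_x^{\an})$ if and only if $(x,\eta\omega^{-1})\in X_\infty$.

In particular, $J(\Pi_x^{\an})\ne0$ if and only if $x$ lies under a point of $X_\infty$, and $J(\Pi^{\an}_x)=0$ if $\rho_x$ is not trianguline.\footnote{Here ``trianguline'' allows a finite extension of $L$.}
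\end{theorem}

This follows from a comparison between $J$ and $J_B$ that holds for all $G$ (Theorem \ref{compare}). We do not prove that every trianguline $\rho_x$ has $J(\Pi_x^{\an})\neq0$. The theorem shows that this is equivalent to $x$ lying under $X_\infty$, a modularity problem of the kind studied in \cite{BHS}.

\section{Completions of highest weight modules}

\subsection{Dimensions and multiplicities}\label{dim}

Fix a cocharacter $\zeta$ of $T$, defined over $\qp$, with positive weights on $\nn$. Let $\tau\in\tor$ be its derivative. Let $K$ be a special parahoric subgroup attached to a vertex in the apartment of the maximal split subtorus of $T$, so that $G=KB$. The Lie algebra of the Bruhat--Tits model of $K$ is a $K$-stable lattice in $\Lie G$, graded by $\zeta$. Let $\h$ be its multiple by a large power of $p$, and put $\h_\OO=\h\otimes\OO$.

Put $q=p$ if $p>2$, and $q=4$ if $p=2$. Then $[\h,\h]\subset p\h$, and the groups $H_n=\exp(qp^n\h)$ are uniform and normal in $K$. We take $H=H_0$. The map $y\mapsto\exp(qp^ny)$ identifies $\h/p\h$ with $H_n/H_{n+1}$. Writing $N_n=N\cap H_n$, and similarly for other subgroups, the product map $\bar N_n\times T_n\times N_n\to H_n$ is an isomorphism of rigid analytic polydiscs.

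Let $U_n^\circ$ be the $p$-adic completion of $U(p^n\h_\OO)$, and let $U_n=U_n^\circ[1/p]$. Then $U_n^\circ/\varpi=k[x_1,\dots,x_d]$, and the exponential series embeds $H_n$ in $U_n^\times$. We use the following standard facts, for which see \cite[\S\S4, 5, 7, 8]{ST1}, \cite[\S3]{AW} and \cite[\S\S2, 3]{DPS2}.

\smallskip
$\bullet$ $U_n$ is a noetherian Banach algebra, flat on both sides over $U(\g)$ and over $\Lambda(H_n)$. The distribution algebra $D(H,L)$ is flat over $\Lambda(H)$. For a finitely generated $\Lambda(H)$-module $M$,
$$M^{\an}:=D(H,L)\otimes_{\Lambda(H)}M=\varprojlim_n M_n,\qquad\text{where } M_n=U_n\otimes_{\Lambda(H_n)}M.$$
If $M=\Pi^*$, then $M^{\an}=(\Pi^{\an})^*$.

$\bullet$ A finitely generated module $Y$ over $U(\g)$, $U_n$ or $\Lambda(H)$ has a Hilbert function $\chi_Y(m)$, given respectively by
$$\dim_L(\Fil_mU(\g))Y_0,\qquad \dim_k k[x]_{\le m}\bar Y_0,\qquad \dim_k\bar Y/\aug_0^{m+1}\bar Y .$$
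Here $\bar Y$ is the reduction of a finitely generated lattice, $Y_0$ and $\bar Y_0$ are finite-dimensional generating subspaces, and $\aug_n$ denotes the maximal ideal of $k[[H_n]]$. This function is eventually polynomial. Its degree is $\dim Y$. For $j\geq\dim Y$, the integer $e_j(Y)$ is $j!$ times its coefficient of $m^j$. These numbers are independent of the choices. The dimension of an extension is the larger of the two dimensions, and $e_j$ is additive on modules of dimension $\le j$.

$\bullet$ Let $\mathcal A$ be $U_n$ or $\Lambda(H_n)$. It is Auslander regular, and $d-\dim Y$ is the least $i$ with $\Ext^i_{\mathcal A}(Y,\mathcal A)\ne0$. Moreover $Y$ has no nonzero submodule of dimension $<j$ if and only if
\begin{equation}\label{pure}
\Ext^i_{\mathcal A}(\Ext^i_{\mathcal A}(Y,\mathcal A),\mathcal A)=0\quad\text{for all } i>d-j .
\end{equation}
For Iwasawa modules these Ext groups do not change on passing to an open subgroup.

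\smallskip
In particular $\Pi^*$ has a finite $G$-stable filtration with pure graded pieces, namely its dimension filtration. Dimension, $e_j$ and purity are unchanged by finite extensions of $L$.

\begin{proposition}\label{upper}
Let $M$ be a finitely generated $\Lambda(H)$-module, pure of dimension $j$. Then every nonzero submodule of $M_n$ has dimension $j$, and $e_j(M_n)\le p^{nj}e_j(M)$.
\end{proposition}

\begin{proof}
Write an $H$-stable lattice of $M$ as $\OO[[H_n]]^r/I$, and let $\bar M$ be its reduction. Give $M_n$ the lattice which is the image of $(U_n^\circ)^r$. Let $X_1,\dots,X_d$ be a basis of $\h$, and put $b_i=\exp(qp^nX_i)-1$. We have $b_i/q\equiv p^nX_i$ modulo $pU_n^\circ$. So the ordered monomials $(b/q)^\alpha$ form an orthonormal basis of $U_n$, reducing to the $x^\alpha$.

Fix $m$. Choose $f_1,\dots,f_s\in I$ lifting a basis of the image of $I$ in $(k[[H_n]]/\aug_n^{m+1})^r$. Consider a combination $f=\sum c_if_i$ with $\max|c_i|=1$. It has an expansion $\sum a_\alpha b^\alpha$ with $a_\alpha\in\OO^r$, and $\|a_\alpha\|=1$ for some $|\alpha|\le m$. Thus $f$ has norm at least $|q|^m$ in $U_n^r$, while its terms with $|\alpha|>m$ have smaller norm.

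It follows that the unit ball of $\sum Lf_i\subset U_n^r$ reduces to an $s$-dimensional subspace of $k[x]^r_{\le m}$. This subspace maps to zero in the reduction of $M_n$. Hence
$$\chi_{M_n}(m)\le r\binom{m+d}{d}-s=\dim_k\bar M/\aug_n^{m+1}\bar M .$$

The symbols of the $b_i$ in the polynomial ring $\gr k[[H]]$ are the $p^n$-th powers of the variables. So the graded ideal of the closed right ideal $\aug_n^{m+1}k[[H]]$ contains all monomials of degree $\geq p^n(m+d+1)$. By completeness, this right ideal contains $\aug_0^{p^n(m+d+1)}$. Therefore $\chi_{M_n}(m)\le\chi_M(p^n(m+d+1))$, which gives $\dim M_n\le j$ and the bound on $e_j$.

Finally, condition \eqref{pure} passes from $M$ to $M_n$ by flatness.
\end{proof}

\subsection{A divergence lemma}\label{cyclic}

Let $E=U(\g)v$ be a nonzero cyclic module and $I$ the annihilator of $v$. Put $A=\Sym(\g)/\gr I=\bigoplus A_m$. The zero set $\mathcal V(E)\subset\g^*$ of $\gr I$ is a cone of dimension $\dim E$.

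Let $\lat$ be any $\OO$-lattice in $\g$, and $A^{\lat}$ the image of $\Sym(\lat)$ in $A$. For large $n$ the lattice $p^n\lat$ is a Lie algebra. We then write $E_n^{\lat}$ for the $p$-adic completion of $U(p^n\lat)v$, with $p$ inverted. For $\lat=\h_\OO$ this is $E_n:=U_n\otimes_{U(\g)}E$. Put $\Phi^n_m=(\Fil_mU(p^n\lat))v$.

\begin{lemma}\label{strict}
There is $n_0$ such that, for all $n\ge n_0$ and all $m$, the symbol map $\Phi_m^n/\Phi^n_{m-1}\to A_m$ is injective, with image $p^{nm}A_m^{\lat}$.
\end{lemma}

\begin{proof}
Only injectivity needs proof. Choose finitely many homogeneous generators $s_i$, of degrees $m_i$, of the ideal $\Sym(\lat)\cap\gr I$ of $\Sym(\lat)$. Choose $u_i\in I$ with symbol $s_i$. For $n$ large, we have $p^{nm_i}u_i\in\Fil_{m_i}U(p^n\lat)$ for all $i$.

Suppose that $u\in\Fil_mU(p^n\lat)$ and that $uv$ has symbol zero in $A_m$. The degree $m$ symbol of $u$ is then $p^{nm}\sum c_is_i$, with $c_i\in\Sym^{m-m_i}(\lat)$. Lift $p^{n(m-m_i)}c_i$ to $\tilde c_i\in\Fil_{m-m_i}U(p^n\lat)$. The element $u-\sum\tilde c_i\,p^{nm_i}u_i$ lies in $\Fil_{m-1}U(p^n\lat)$ and sends $v$ to $uv$.
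\end{proof}

Fix such an $n_0$. As $A_m^{\lat}$ is free, we can write $\Phi_m^{n_0}=\Phi_{m-1}^{n_0}\oplus C_m$. For $n\geq n_0$ we get
$$U(p^n\lat)v=\sum_m p^{(n-n_0)m}\Phi_m^{n_0}=\bigoplus_m p^{(n-n_0)m}C_m .$$
Give $C_m[1/p]$ the norm with unit ball $C_m$. Then $E_n^{\lat}\to E_{n_0}^{\lat}$ is injective, and
\begin{equation}\label{growth}
E_n^{\lat}=\Big\{\sum_m w_m\ :\ w_m\in C_m[1/p],\quad |p|^{-(n-n_0)m}\|w_m\|\to0\Big\}.
\end{equation}
Also, $\Phi^n_m$ is a direct summand of $U(p^n\lat)v$, of rank $\chi_E(m)$. Taking $\lat=\h_\OO$, we find $\dim E_n=\dim E$ for large $n$.

\begin{lemma}\label{diverge}
Let $y\in\lat$. Suppose that some $L$-point $\xi$ of $\mathcal V(E)$ satisfies $\xi(\lat)\subset\OO$ and $|\xi(y)|=1$. If $a\in L$ and $|qp^{n-1}|\le|a|\le|p|^{n_0+3}$, then the element $\exp(ay)v$ of $E^{\lat}_{n_0}$ does not belong to $E_n^{\lat}$.
\end{lemma}

\begin{proof}
Put $a'=a/p^{n_0}$, so that $\exp(ay)v=\sum_i (a'^i/i!)(p^{n_0}y)^iv$. We compute its component $w_m$ when $m$ is a power of $p$.

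The vector $(p^{n_0}y)^iv$ lies in $\Phi_i^{n_0}$. So its component in $C_m$ is zero for $i<m$, and has norm at most $1$ for all $i$. For $i=m$ the norm is exactly $1$: indeed $\xi$ defines a ring map $A^{\lat}\to\OO$ sending $y$ to a unit, so $y^m\notin\varpi A^{\lat}_m$.

For $l\geq 1$ we have $v_p((m+l)!/m!)\le 2l$. If $l<m$ this valuation equals $v_p(l!)$, and otherwise it is at most $m+l$. Since $|a'|\le|p|^3$, the term $i=m$ strictly dominates all the later ones. Thus $\|w_m\|=|a'^m/m!|$, and
$$|p|^{-(n-n_0)m}\|w_m\|=\left|\frac{(a/p^n)^m}{m!}\right|\ge\left|\frac{(q/p)^m}{m!}\right|\geq|p| .$$
(For $p=2$ we used $v_2(m!)=m-1$.) We conclude by \eqref{growth}.
\end{proof}

\subsection{Conjugates of a simple highest weight module}

For $\lambda\in\tor^*$, let $\Delta(\lambda)$ be the Verma module of highest weight $\lambda$ with respect to $\bb$. In this subsection $E$ is its simple quotient and $v$ is a highest weight vector. Write $E=\bigoplus_{i\geq0}E^i$, where $\tau$ acts on the finite-dimensional space $E^i$ by $\lambda(\tau)-i$.

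The product $\hat E=\prod_iE^i$ is a $\g$-module, and $\hat E^{\nn}=Lv$ because $\nn$ is graded. The group $\bar N$ acts on $\hat E$ by exponential series, compatibly with its adjoint action on $\g$.

\begin{lemma}\label{simple}
1) For large $n$, the $U_n$-module $E_n$ is simple, it embeds in $\hat E$, and its $\tau$-finite vectors are exactly $E$.

2) Let $X$ be a $U(\g)$-module of finite length whose composition factors are highest weight modules. For large $n$, the module $X$ embeds in $X_n=U_n\otimes_{U(\g)}X$, and it meets every nonzero submodule of $X_n$.
\end{lemma}

\begin{proof}
1) The lattice $U(p^n\h_\OO)v$ is graded, since $\h$ is, and it is free over $\OO$ by \ref{cyclic}. So $E_n$ is the completed orthogonal sum of the $E^i$. This gives the last two assertions.

Let $Y\subset E_n$ be a submodule. It is closed, since $U_n$ is noetherian. Let $w=\sum w_i\in Y$. By approximation with polynomials, $\sum\phi(i)w_i\in Y$ for every continuous function $\phi:\zp\to L$. Taking for $\phi$ the indicator function of $i+p^s\zp$ and letting $s\to\infty$, we get $w_i\in Y$. If $Y\neq0$, it therefore meets $E$, so it contains $v$ and equals $E_n$.

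2) The functor $X\mapsto X_n$ is exact, and taking $\tau$-finite vectors is left exact. By 1) and induction on the length, $X$ is identified with the $\tau$-finite vectors of $X_n$. A nonzero submodule of $X_n$ contains a simple one, which is isomorphic to some $E_n$ and so has a nonzero $\tau$-finite vector.
\end{proof}

For $g\in K$, let ${}^gE_n$ be $E_n$ with the action of $U_n$ twisted by $\Ad(g)^{-1}$. Put
$$\Gamma_n=\{g\in K\ :\ {}^gE_n\simeq E_n\}.$$
This subgroup contains $H_n\subset U_n^\times$, so it is open. It contains $K\cap B$, because $\lambda$ is invariant under $B$. By base change, $\Gamma_{n+1}\subset\Gamma_n$.

Let $\pp\subset\g$ be the subspace of linear functions vanishing on $\mathcal V(E)$. It contains $\bb$. It is a subalgebra, since the radical of $\gr I$ is closed under the Poisson bracket \cite{Ga}. So $\pp$ is a parabolic subalgebra. Let $j'$ be the codimension of $\pp\cap\Lie G$ in the $\qp$-vector space $\Lie G$. Then
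\begin{equation}\label{ineq}
\dim E\le\dim_L\g/\pp\le j'\le\nu .
\end{equation}

\begin{proposition}\label{conj}
There is $c\geq0$ such that the following hold for all large $n$.

1) $[K:\Gamma_n]\ge p^{(n-c)j'}$.

2) If $j'=\dim E$, then $\pp$ is defined over $\qp$, and one can take $c=0$.

3) If $\dim E=\nu$, then $[K:\Gamma_n]\geq|H\backslash G/B|\cdot p^{n\nu}$.

4) If $E'$ is a simple highest weight module and ${}^gE'_n\simeq E_n$ for some $g\in K$, then $E'\simeq E$.
\end{proposition}

\begin{proof}
1) Extending $L$ can only enlarge $\Gamma_n$. So we may choose $L$-points $\xi_1,\dots,\xi_s$ of the cone $\mathcal V(E)$ which span $\pp^\perp$ and satisfy $\xi_i(\h)\subset\OO$. Put $|y|_E=\max_i|\xi_i(y)|$.

The lattice $\h'=p\h+(\h\cap\pp)$ has index $p^{j'}$ in $\h$. The function $|\cdot|_E$ does not vanish on the compact set $\h\setminus\h'$, so it is at least $|p|^c$ there for some $c\geq 0$. Put
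$$\lat=\{y\in p^{-c}\h_\OO\ :\ |y|_E\le1\}\supset\h_\OO .$$
Choose $n_0$ beyond which Lemma \ref{strict} holds for both $\h_\OO$ and $\lat$, and Lemma \ref{simple} holds for $E$. We claim that, for $n\ge n_0+c+4$,
\begin{equation}\label{claim}
y\in\h\setminus\h'\quad\Longrightarrow\quad \exp(qp^{n-1-c}y)\notin\Gamma_n .
\end{equation}

Suppose that $g=\exp(qp^{n-1-c}y)$ lies in $\Gamma_n$. Then $E_n$ contains a vector $v'\ne0$ killed by $\Ad(g)\nn$. Now $g\in U_{n_0}^\times$ and $E_n\subset E_{n_0}$, so $g^{-1}v'\in E_{n_0}^{\nn}=Lv$. Hence $gv\in E_n$. Applying $E_{n_0}\to E_{n_0}^{\lat}$, we get $gv\in E_n^{\lat}$.

Choose $i$ such that $\alpha=\xi_i(y)$ has absolute value $|y|_E$. Then $|p|^c\le|\alpha|\le1$ and $y/\alpha\in\lat$. Lemma \ref{diverge} applies to $y/\alpha$, with $\xi=\xi_i$ and $a=qp^{n-1-c}\alpha$, and gives a contradiction. This proves \eqref{claim}.

Taking $p$-th powers, we deduce that for $0\le i\le n-1-c$ the image of $\Gamma_n\cap H_i$ in $H_i/H_{i+1}=\h/p\h$ lies in $\h'/p\h$. Therefore
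\begin{equation}\label{index}
[H:H\cap\Gamma_n]\ge p^{(n-c)j'} .
\end{equation}

2) The first two inequalities of \eqref{ineq} are now equalities. So $\mathcal V(E)=\pp^\perp$, and $\pp$ is spanned by $\pp\cap\Lie G$. We can take for the $\xi_i$ a basis of $\Hom(\h/(\h\cap\pp),\zp)$. Then $|y|_E=1$ on $\h\setminus\h'$.

3) Here $j'=\nu$, $\pp=\bb$ and $c=0$. Let $\mathfrak s$ be the Lie algebra of the closed subgroup $\Gamma_\infty=\bigcap\Gamma_n$. By \eqref{claim}, the saturated sublattice $\mathfrak s\cap\h$ lies in $\h'$, so $\dim\mathfrak s\le d-\nu$. As $\mathfrak s\supset\Lie B$, we have $\mathfrak s=\Lie B$. So $\Gamma_\infty$ normalizes $\Lie B$, and is contained in $B$.

By compactness, $\Gamma_n\subset H(K\cap B)$ for large $n$. The latter group has index $|H\backslash G/B|$ in $K$. We conclude by \eqref{index}.

4) Let $\lambda'$ be the highest weight of $E'$. Since $\bar NB$ is dense in $G$, we may multiply $g$ by an element of $H_n$ and assume that $g\in\bar uB$ with $\bar u\in\bar N$. Then $E_n\subset\hat E$ contains a vector $v'\ne0$ on which $\Ad(\bar u)x$ acts by $\lambda'(x)$, for all $x\in\bb$. The vector $\bar u^{-1}v'$ lies in $\hat E^{\nn}=Lv$ and has weight $\lambda'$. So $\lambda'=\lambda$.
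\end{proof}

\section{Finiteness and vanishing of the Jacquet module}

For $M=\Pi^*$, let $\mathcal J(M)$ be the space of vectors of $M^{\an}$ that are killed by $\nn$ and generate a finite-dimensional $U(\tor)$-module. This section proves the following result, and deduces Theorems \ref{A} and \ref{B} from it.

\begin{theorem}\label{general}
Let $\Pi$ be any admissible Banach representation of $G$, and $M=\Pi^*$. Then $\mathcal J(M)$ is finite-dimensional, and $N$ acts trivially on it. Suppose that $\Pi$ is pure. If $\mathcal J(M)\ne0$, then $\dim\Pi=\dim G/P$ for a parabolic $P$ defined over $\qp$. If $\dim \Pi=\nu$, then
$$\dim_L\mathcal J(M)\le|W|\cdot\frac{e_\nu(M)}{|H\backslash G/B|}.$$
\end{theorem}

\subsection{Counting composition factors}

Suppose that $M$ is pure of dimension $j$. Let $V\subset\mathcal J(M)$ be a nonzero finite-dimensional $\tor$-stable subspace. After extending $L$, we may assume that its weights are defined over $L$. The module $X=U(\g)V$ is a successive extension of quotients of Verma modules, so it has finite length. Let $\ell(X)$ be the number of its composition factors of dimension $j$, counted with multiplicity.

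\begin{proposition}\label{count}
Every nonzero submodule of $X$ has dimension $j$, and $j=\dim G/P$ for a parabolic $P$ defined over $\qp$. Moreover $\ell(X)\le e_j(M)$. If $j=\nu$, then $\ell(X)\le e_\nu(M)/|H\backslash G/B|$.
\end{proposition}

\begin{proof}
The kernels of the maps $X\to M_n$ decrease and have zero intersection. As $X$ has finite length, they vanish for large $n$. By Lemma \ref{simple}, the map $X_n\to M_n$ is then injective for large $n$. Completion preserves the dimension of each composition factor (see \ref{cyclic}), so the first assertion follows from Proposition \ref{upper}.

The group $K$ acts on $M_n$ by $g(u\otimes m)=\Ad(g)u\otimes gm$. The submodule $Y=\sum_{g\in K/H_n}gX_n$ of $M_n$ has finite length. For each composition factor $E$ of $X$ and each $g\in K$, the simple module ${}^gE_n$ occurs in $Y$ at least $[X:E]$ times. The module $E_n$ has $[K:\Gamma_n(E)]$ pairwise non-isomorphic conjugates. By Proposition \ref{conj}, 4), different $E$ give different conjugates. Since $e_j({}^gE_n)\geq1$ when $\dim E=j$, Proposition \ref{upper} yields, for all large $n$,
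\begin{equation}\label{main}
\sum_{\dim E=j}[X:E]\cdot[K:\Gamma_n(E)]\ \le\ e_j(Y)\ \le\ e_j(M_n)\ \le\ p^{nj}e_j(M).
\end{equation}

Let $E$ be a factor of dimension $j$; there is at least one. Letting $n\to\infty$ in \eqref{main} and using Proposition \ref{conj}, 1), we find $j'\le j$. By \eqref{ineq}, $j=\dim_L\g/\pp=j'$. So $\pp$ is defined over $\qp$, and is the Lie algebra of the required $P$. The two bounds follow on inserting parts 2) and 3) of Proposition \ref{conj} in \eqref{main}.
\end{proof}

For a simple highest weight module $E$, put $c(E)=\sum_\lambda[\Delta(\lambda):E]$. Only the $\lambda$ in one dot orbit of $W$ contribute, so $c(E)$ is finite. If $\dim E=\nu$, then $[\Delta(\lambda):E]\le e_\nu(\Delta(\lambda))=1$, and hence $c(E)\le|W|$.

\begin{lemma}\label{sing}
Let $X$ be a $U(\g)$-module of finite length whose composition factors are highest weight modules. Suppose that all its nonzero submodules have dimension $j$. Then
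$$\dim_LX^{\nn}\le\sum_{\dim E=j}[X:E]\,c(E).$$
\end{lemma}

\begin{proof}
Let $E\subset X$ be simple. Let $X'/E$ be the largest submodule of $X/E$ of dimension $<j$. Then $X/X'$ satisfies the hypothesis of the lemma. By induction and left exactness, it suffices to show that $\dim X'^{\,\nn}\le c(E)$.

Every nonzero submodule of $X'$ has dimension $j$, and so contains $E$. An element of $\tor$ acts locally finitely on $X'$. Its nilpotent part is a $\g$-endomorphism of $X'$ which kills $E$. The image of this endomorphism has dimension $<j$, so it is zero. Thus $\tor$ acts semisimply, and $X'^{\,\nn}=\bigoplus_\lambda\Hom_\g(\Delta(\lambda),X')$. The socle of $X'$ is $E$, so d\'evissage of $\Delta(\lambda)$ gives $\dim\Hom_\g(\Delta(\lambda),X')\le[\Delta(\lambda):E]$.
\end{proof}

\subsection{Proofs of the finiteness theorems}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose first that $M$ is pure of dimension $j$. Let $V$ run through the directed set of finite-dimensional $\tor$-stable subspaces of $\mathcal J(M)$. The multiset of $j$-dimensional composition factors of $\bar L\otimes_L U(\g)V$ increases with $V$. By Proposition \ref{count} it has at most $e_j(M)$ elements, so it is eventually constant. Lemma \ref{sing} then bounds $\dim V$ independently of $V$, and $\mathcal J(M)$ is finite-dimensional. The last two assertions of the theorem follow from the same two results, together with $c(E)\le|W|$ for $\dim E=\nu$.

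The functor $\mathcal J$ is left exact. So the dimension filtration gives finiteness for all $M$.

For the action of $N$, we use the argument by which \cite{Do} passes from the Lie algebra to the group. The space $\mathcal J(M)$ is a finite-dimensional locally analytic representation of $B$, killed by $\nn$. The subgroup of $N$ acting trivially is therefore open. It is normalized by $T$, so it is all of $N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
The algebra $Z(\g)$ acts on $(M^{\an})^{\nn}$ through the Harish-Chandra projection to $U(\tor)$, and $U(\tor)$ is finite over the image of this projection. The hypothesis thus gives $(M^{\an})^{\nn}=\mathcal J(M)$. By Theorem \ref{general},
$$J^*(\Pi^{\an})\subset(M^{\an})^{\nn}=\mathcal J(M)\subset J^*(\Pi^{\an}).$$

It remains to study $\Pi_0=\mathcal C(G/B,L)$. Its dual is a direct sum of $|H\backslash G/B|$ conjugates under $K$ of the module $\Lambda(H)\otimes_{\Lambda(B_0)}L$. The natural lattice in this module has a reduction whose graded module is a polynomial ring in $\nu$ variables. So the module has $e_\nu=1$. Its proper quotients have dimension $<\nu$, so it is pure. Hence $e_\nu(\Pi_0^*)=|H\backslash G/B|$, and the bound of Theorem \ref{general} is $|W|\mu(\Pi)$.

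Finally, $\Pi_0^{\an}$ has an infinitesimal character. The Dirac measure at the base point generates a copy of $\Delta(0)$ in its dual. By Verma's theorem $\Delta(0)$ contains $\Delta(w\cdot0)$ for each $w\in W$. So $\dim J^*(\Pi_0^{\an})\ge|W|$, and the bound is attained.
\end{proof}

\begin{remark}\label{gl2}
The proof allows one to replace $|W|$ by the largest $c(E)$, for $E$ of dimension $\nu$ with an infinitesimal character occurring in $(\Pi^{\an})^*$. For the representation $\Pi(V)$ of $\GL_2(\qp)$, this number is $2$ if the Sen weights of $V$ differ by a nonzero integer, and $1$ otherwise. Up to finite-dimensional constituents, the reduction of $\Pi(V)$ is either supersingular or made of two principal series. This gives $\mu(\Pi(V))=2$ (see \cite{Mo} for the supersingular case, with $p$ odd), and hence the bounds stated in the introduction.
\end{remark}

\section{Comparison with Emerton's Jacquet module}

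Let $R$ be a commutative noetherian $L$-algebra, and $\m$ a maximal ideal with residue field $L$. Let $\mathcal M$ be a module over $R\otimes_L\Lambda(G)$, where $\Lambda(G)=L[G]\otimes_{L[H]}\Lambda(H)$. We assume that, for some $h\geq0$:

\smallskip
$\bullet$ $R_\m$ is regular of dimension $h+\beta$;

$\bullet$ there is an $\mathcal M$-regular sequence $y_1,\dots,y_h\in\m$ such that $Q=\mathcal M/(y_1,\dots,y_h)\mathcal M$ is finite free over $\Lambda(H)$.

\smallskip
Then $Q=\Sigma^*$ for an admissible Banach representation $\Sigma$ of $G$, with a commuting action of $R$. The dual of $\Pi=\Sigma[\m]$ is $M=\mathcal M/\m\mathcal M$.

\begin{theorem}\label{compare}
Suppose that $\dim\Pi\le\nu$. Let $\eta:T\to L^*$ be a continuous character, and put $\delta=\eta\omega^{-1}$. Then
$$\Hom_T(J(\Pi^{\an}),\eta)\neq0\quad\Longleftrightarrow\quad\Hom_T(\delta,J_B(\Pi^{\an}))\ne0 .$$
\end{theorem}

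We will identify these two spaces with the dual of the cosocle, and with the socle, of one finite-dimensional module, taken at one maximal ideal.

\subsection{Two vanishing results}

The first lemma is a form of ``miracle flatness'', in the spirit of Gee--Newton \cite{GN}. The second is a variant of the computation of Lie algebra homology in \cite[\S3]{ST2}. Fix a resolution $\mathcal F_\bullet$ of $L=R/\m$ by finite free $R$-modules.

\begin{lemma}\label{depth}
We have $\Ext^i_R(L,Q)=0$ for $i<\beta$, and $\Ext^\beta_R(L,Q)\simeq M$ as $\Lambda(G)$-modules.
\end{lemma}

\begin{proof}
The complex $C^\bullet=\Hom_R(\mathcal F_\bullet,Q)$ consists of finite free $\Lambda(H)$-modules, in degrees $\geq0$. Let $Z\subset C^i=Q^r$ be the cocycles. Then $H^i(C^\bullet)$ is a quotient of $Z/\m Z$.

Let central variables act on $Q$ through generators of $\m$. The Artin--Rees lemma, over the resulting polynomial ring over $\Lambda(H)$, gives $Z\cap\m^sQ^r\subset\m Z$ for some $s$. So $H^i(C^\bullet)$ is a subquotient of $Q^r/\m^sQ^r$. This last module is filtered by quotients of powers of $M$. Hence $\dim H^i(C^\bullet)\le\nu$.

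Let $Y=H^i(C^\bullet)$ be the first nonzero cohomology group, if there is one. Then the hyper-Ext group $\Ext^i_{\Lambda(H)}(Y,C^\bullet)=\Hom(Y,Y)$ is nonzero. But $\Ext^b_{\Lambda(H)}(Y,C^a)=0$ for $b<d-\nu=\beta$ and all $a$. So $i\geq\beta$, which is the first assertion.

Each $y_l$ acts as zero on $\Ext_R^\bullet(L,-)$. The long exact sequences attached to $y_h,\dots,y_1$, together with the vanishing just proved, give $\Ext_R^\beta(L,Q)\simeq\Ext_R^{h+\beta}(L,\mathcal M)$. The Koszul resolution of $L$ over $R_\m$ identifies the latter with $\mathcal M/\m\mathcal M$.
\end{proof}

Put $\sigma=(\Sigma^{\an}\otimes\delta^{-1})^{\bb}$. This is a space of compact type, with a smooth action of $B$ and a commuting action of $R$.

\begin{lemma}\label{poincare}
We have $H^i(\bb,Q^{\an}\otimes\eta)=0$ for $i<\beta$, and $H^\beta(\bb,Q^{\an}\otimes\eta)\simeq\sigma^*$ as $R[B]$-modules.
\end{lemma}

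\begin{proof}
As a representation of $B_0$, the space $\Sigma^{\an}\otimes\delta^{-1}$ is isomorphic to $\mathcal C^{\an}(\bar N_0\times B_0,L)^r$, with $B_0$ acting by right translation. Its Chevalley--Eilenberg cochain complex for $\bb$ is thus a sum of locally analytic de Rham complexes along $B_0$. By the Poincar\'e lemma, it is a resolution of $\sigma$.

The terms are of compact type and the differentials have closed image, so the differentials are strict. By Hahn--Banach, the dual complex has homology $\sigma^*$, concentrated in degree $0$. This dual is the chain complex $C_\bullet(\bb,Q^{\an}\otimes\delta)$.

Finally, for any module $Y$ there is a natural isomorphism $C_i(\bb,Y)\simeq C^{\beta-i}(\bb,Y\otimes\wedge^\beta\bb)$, compatible with the differentials up to sign. The group $B$ acts on $\wedge^\beta\bb$ by $\omega$, and $\delta\omega=\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{compare}}

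Consider the first quadrant double complex $\Hom_R(\mathcal F_\bullet,C^\bullet(\bb,Q^{\an}\otimes\eta))$. By Lemma \ref{depth} and the flatness of $D(H,L)$, its total cohomology in degree $\beta$ is $(M^{\an}\otimes\eta)^{\bb}$. By Lemma \ref{poincare}, the same group is $\sigma^*[\m]$. Taking $B$-invariants, we obtain
\begin{equation}\label{dual}
\Hom_T(J(\Pi^{\an}),\eta)=(M^{\an}\otimes\eta)^B\simeq(\sigma^*)^B[\m].
\end{equation}

Put $S=\sigma^{B_0}$. We view it as the space of vectors of $\Sigma^{\an}$ on which $B_0$ acts by $\delta$. Let $e:\sigma\to S$ be the projector given by averaging over $B_0$. It is continuous, since on the $H_n$-analytic vectors it is a finite average.

Let $T^+=\{t\in T: tN_0t^{-1}\subset N_0\}$. For $t\in T^+$, let $\pi_t$ be the operator $e\circ t$ on $S\subset\sigma$. It is $\delta(t)^{-1}$ times Emerton's Hecke operator, and the $\pi_t$ commute. Let $\mathcal I\subset R[T^+]$ be the maximal ideal generated by $\m$ and the $\pi_t-1$. By \cite[Prop.~3.2.12]{Em}, the eigenspaces of $J_B$ are the Hecke eigenspaces in the $N_0$-invariants. Thus
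\begin{equation}\label{sub}
\Hom_T(\delta,J_B(\Pi^{\an}))=S[\mathcal I].
\end{equation}

We have $ete=et$ on $\sigma$ for $t\in T^+$, because $tB_0t^{-1}\subset B_0$. Moreover $B_0$ and $T^+$ generate the group $B$. So $f\mapsto f\circ e$ identifies the elements of $S^*$ fixed by all the $\pi_t$ with $(\sigma^*)^B$. Hence \eqref{dual} becomes
\begin{equation}\label{quot}
\Hom_T(J(\Pi^{\an}),\eta)\simeq S^*[\mathcal I].
\end{equation}

Let $z=\zeta(p)\in T^+$. The next lemma is the usual compactness argument for eigenvarieties (compare \cite[\S4.2]{Em}).

\begin{lemma}\label{riesz}
There is a topological decomposition $S=S'\oplus S''$, stable under $R[T^+]$, such that $S'$ is finite-dimensional and $\pi_z-1$ is bijective on $S''$.
\end{lemma}

\begin{proof}
Let $S_n\subset S$ be the Banach space of $H_n$-analytic vectors. Then $S=\varinjlim S_n$. The inclusions $S_n\to S_{n+1}$ are compact, since $\Sigma\simeq\mathcal C(H,L)^r$.

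Take $n$ so large that $\delta$ is analytic on $T_n$ and $z^{-1}N_nz\subset N_0$. For $w\in S_{n+1}$ and $\bar utu\in\bar N_nT_nN_n$, we have in $\Sigma$
$$\bar utu\cdot zw=\delta(t)\,z\,(z^{-1}\bar uz)\,w,\qquad z^{-1}\bar uz\in\bar N_{n+1}.$$
So $zw$ is $H_n$-analytic. So are its translates by $N_0$, which normalizes $H_n$. Thus $\pi_z$ maps $S_{n+1}$ into $S_n$, and this map is continuous by the closed graph theorem. It follows that $\pi_z$ is compact on $S_n$.

Riesz theory \cite{Se} gives a topological decomposition $S_n=S'_n\oplus S_n''$. Here $S_n'$ is the finite-dimensional generalized kernel of $\pi_z-1$, and $\pi_z-1$ is bijective on $S''_n$. These decompositions are compatible as $n$ varies. As $\pi_z$ is bijective on $S'_{n+1}$, we have $S'_{n+1}=S'_n$.

Now pass to the limit. The two summands are the kernel and the image of a large power of $\pi_z-1$, so they are stable under $R[T^+]$.
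\end{proof}

Since $\pi_z-1\in\mathcal I$, the spaces \eqref{sub} and \eqref{quot} are $S'[\mathcal I]$ and $(S'/\mathcal IS')^*$ respectively. As $S'$ is finite-dimensional, each is nonzero exactly when $\mathcal I$ lies in the support of $S'$. This proves Theorem \ref{compare}.\qed

\subsection{Patched representations}

We now prove Theorem \ref{C}. The representation $\Pi_x^{\an}$ has an infinitesimal character \cite[Th.~9.27]{DPS1}, so $J(\Pi_x^{\an})$ is finite-dimensional by Theorem \ref{A}. If $n=2$, the main theorem of \cite{So} then gives $\dim\Pi_x\le[F:\qp]=\nu$.

We use the following properties of the construction in \cite[\S2]{CEG}.

\smallskip
$\bullet$ There is a local map $S_\infty=\OO[[y_1,\dots,y_h]]\to R_\infty$ such that $M_\infty$ is finite projective over $S_\infty[[\GL_n(\OO_F)]]$. The action of $\GL_n(\OO_F)$ extends to an action of $G$ commuting with $R_\infty$.

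$\bullet$ The ring $R_\infty$ is a power series ring over a completed tensor product of local deformation rings. One factor is the universal framed deformation ring for $F$. The others have regular generic fibre.

$\bullet$ If $H^2(\mathrm{Gal}(\bar F/F),\mathrm{ad}\,\rho_x)=0$, then $R_\infty[1/p]$ is regular at $x$, of dimension $h+[F:\qp]n(n+1)/2=h+\beta$.

\smallskip
The group $H^2$ above is dual to $\Hom(\rho_x,\rho_x(1))$. It vanishes because $\rho_x$ is irreducible and $\det\rho_x\neq\det\rho_x(1)$. After a translation of the variables, we may assume that the $y_i$ vanish at $x$. We take $K=\GL_n(\OO_F)$. Then $M_\infty$ is free over the local ring $S_\infty[[H]]$. So $R=R_\infty[1/p]$ and $\mathcal M=M_\infty[1/p]$ satisfy the hypotheses of Theorem \ref{compare}.

By the construction of the patched eigenvariety, $(x,\delta)\in X_\infty$ if and only if $\Hom_T(\delta,J_B(\Pi_x^{\an}))\neq0$ \cite[\S4.1.2]{DiY}. Theorem \ref{compare} therefore gives the description of the characters of $J(\Pi_x^{\an})$. Since this space is finite-dimensional, it is nonzero if and only if some character occurs in it after a finite extension of $L$.

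Finally, $X_\infty$ maps to the trianguline variety (\cite[Th.~3.21]{BHS}, and \cite[\S4.1.2]{DiY} in the present setting). The Galois representation at any point of that variety is trianguline \cite[Th.~6.3.13]{KPX}. This completes the proof.\qed

\begin{remark}
Neither hypothesis of Theorem \ref{A} can be dropped, even for $G=\mathrm{SL}_2(\qp)$. The continuous induction of $\mathcal C(T/z^{\Z},L)$ is an admissible Banach representation, and its analytic Jacquet module surjects onto $\mathcal C^{\an}(T/z^{\Z},L)$. On the other hand, take a direct sum of locally analytic principal series attached to smooth representations of $T$ of finite dimension, all of whose constituents have conductors tending to infinity. It is an admissible locally analytic representation with an infinitesimal character, and its Jacquet module is infinite-dimensional.
\end{remark}

\end{document}
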